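\documentclass[11pt, reqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\law}{\mathcal{L}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\avg}[1]{\langle #1 \rangle}
\newcommand{\tJ}{\widetilde{J}}

\begin{document}
\title{Sharpness and criticality in the Edwards--Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a dichotomy for the Edwards--Anderson spin glass with Gaussian couplings, valid in every dimension and at every positive temperature. It concerns the disorder average of the absolute covariance of two spins, when an arbitrary set of other spins is frozen at values drawn from the Gibbs measure. Either this quantity decays no faster than a fixed power of the distance, or it decays almost exponentially. In the second case the influence of the worst boundary condition also decays almost exponentially, and the Gibbs state is unique. The second case holds on an open set of temperatures, so it cannot end without a diverging length scale. We also show that a spin glass phase without replica symmetry breaking is critical throughout. Truncated correlations in its pure states are not summable, and they satisfy the Fisher--Huse inequality $\theta\le (d-1)/2$. At zero temperature, the critical droplet of a bond has diameter at least $r$ with probability at least $cr^{-d/2}$. In place of correlation inequalities, the proof of the dichotomy uses the log-concavity of the law of the couplings in the gauge of a Gibbs sample.
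\end{abstract}

\section{Introduction}
For the Ising ferromagnet on $\Z^d$, the qualitative behavior of correlations is known at all temperatures. They decay exponentially above the critical temperature \cite{abf}, and no faster than a power at the critical temperature \cite{simon, lieb}. Below it, truncated correlations in the plus and minus states again decay exponentially \cite{dcgr}. The proofs rest on correlation inequalities.

These inequalities fail in the Edwards--Anderson (EA) spin glass \cite{ea}, and the corresponding questions have remained open. Frustration also creates a problem that has no analog in the ferromagnet. A boundary condition may be chosen after looking at the couplings, and it may then have much more influence than a typical one. On a tree, worst boundary conditions and typical ones have different critical temperatures. Uniqueness of the Gibbs state is a statement about the former, whereas physical correlation functions see only the latter.

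Chatterjee \cite{chatterjee} used the gauge symmetry of the EA model to establish several glassy properties of its ground state. In this paper we use the same symmetry at positive temperature. Our main result says that sufficiently fast polynomial decay under typical conditions implies almost exponential decay, even under the worst boundary condition. We then prove lower bounds on correlations in the ordered phase and on critical droplets at zero temperature.

We do not prove that the model on $\Z^d$ has a phase transition when $d\ge 3$, or that it has none when $d=2$. Our positive temperature results describe how the paramagnetic phase must end if it ends, and what an ordered phase must look like if there is one.

The results are stated in the next subsections, followed by a sketch of the method and a discussion of earlier work. Section \ref{proofsec} contains the proofs.

\subsection{The model}
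Take $d\ge 2$ and $L\ge 3$, and let $\T_L$ be the torus $(\Z/L\Z)^d$ with nearest neighbor edges. We write $|x-y|$ for the $\ell^\infty$ distance on $\T_L$ or $\Z^d$. Let $B(x,r):=\{y:|y-x|\le r\}$ and $B_r:=B(0,r)$. For a set of sites $A$, let $\partial A$ be the set of edges with exactly one endpoint in $A$, and let $\sigma_A$ be the restriction of a spin configuration $\sigma$ to $A$. For an edge $e=\{u,v\}$, the symbol $\sigma_e$ denotes the product $\sigma_u\sigma_v$.

Let $J=(J_e)$ be i.i.d.~standard Gaussian random variables. The Gibbs measure at inverse temperature $\beta\in(0,\infty)$ gives $\sigma\in\{-1,1\}^{\T_L}$ the probability
\[
\frac{1}{\mathcal{Z}(J)}\exp\Bigl(\beta\sum_e J_e\sigma_e\Bigr).
\]
Gibbs averages are denoted by $\avg{\cdot}$. The symbols $\P$ and $\E$ refer to the joint law of $J$ and a sample $\sigma$ from the Gibbs measure.

\subsection{Sharpness of the high temperature phase}
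We measure correlations by
\[
g_L(r):=\max_{Z\subseteq \T_L}\ \max_{|x-y|\ge r}\ \E\bigl|\cov(\sigma_x,\sigma_y\mid J,\sigma_Z)\bigr|,\qquad g(r):=\sup_L g_L(r),
\]
where $r$ is a positive integer and an empty maximum is zero. The choice $Z=\emptyset$ gives the spin glass correlation function $\E|\avg{\sigma_x\sigma_y}|$. In general, the set $Z$ does not depend on the disorder, and the spins in $Z$ are frozen at equilibrium values. Thus $g$ involves no worst-case choice of couplings or spins.

For the worst case, fix the spins on $\{z\in\Z^d:|z|=r\}$ in two ways, and take the total variation distance between the two resulting laws of $\sigma_{B_{r/2}}$. Maximize this distance over the two boundary conditions, which may depend on $J$. Let $W(r)$ be the expected value of the maximum.

Set $\kappa:=250d^2$. We have not tried to optimize this exponent. The following theorem is proved in Section \ref{sharpsec}.

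\begin{thm}\label{sharpthm}
There is a constant $C(d)$ such that for every $\beta\in(0,\infty)$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] For all large $r$,
\[
g(r)+W(r)\le \exp\biggl(-\frac{r}{(\log r)^{C(d)}}\biggr).
\]
In particular, the model on $\Z^d$ has a unique Gibbs state for almost every $J$.
\item[(b)] $\limsup_{r\to\infty} r^{\kappa}g(r)=\infty$.
\end{enumerate}
\end{thm}

Thus there is no intermediate phase in which $g(r)$ behaves like $e^{-\sqrt r}$ or $r^{-\log r}$. Moreover, non-uniqueness can always be detected in equilibrium. If a second Gibbs state exists, then (b) holds, however carefully the boundary conditions must be tuned to produce that state.

\subsection{Divergence of the correlation length}
Call $\beta$ \emph{massive} if (a) holds. All small $\beta$ are massive, by the standard comparison with subcritical percolation (see \cite{newman}). By Theorem \ref{sharpthm}, $\beta$ is massive if and only if the length
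\[
\xi(\beta):=\sup_{r\ge 1}\, r\,g(r)^{1/\kappa}
\]
is finite. The next result is proved in Section \ref{opensec}.

\begin{thm}\label{openthm}
The set of massive inverse temperatures is open.
\end{thm}

The function $\xi$ is a supremum of continuous functions of $\beta$, so it is lower semicontinuous. This gives an analog of the lower bound of Simon \cite{simon} for critical ferromagnets.

\begin{cor}
Let $\beta_*>0$ be the infimum of the inverse temperatures that are not massive, and suppose that it is finite. Then (b) holds at $\beta_*$, and $\xi(\beta)\to\infty$ as $\beta\uparrow\beta_*$.
\end{cor}

\subsection{Criticality of the ordered phase}
Let $(J,\Gamma)$ be a subsequential limit in law, as $L\to\infty$, of the couplings and the Gibbs measure on $\T_L$. Then $\Gamma$ is almost surely a Gibbs state on $\Z^d$ for the couplings $J$, and the law of the pair is invariant under the symmetries of the lattice. The conditional law of $\Gamma$ given $J$ is known as a metastate \cite{aw, newman}.

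Draw a configuration from $\Gamma$, and let $\rho$ be the conditional law of the spins given the tail $\sigma$-field. Then $\rho$ is almost surely a pure (that is, extremal) Gibbs state \cite[Chapter 7]{georgii}. The Edwards--Anderson order parameter is
\[
q:=\E\bigl(\rho(\sigma_0)^2\bigr).
\]
We say that \emph{replica symmetry holds} if $\rho(\sigma_e)=\Gamma(\sigma_e)$ almost surely for every edge $e$. This is the case if $\Gamma$ is a mixture of a pure state and its spin flip, as in the droplet and chaotic pairs pictures. It fails in the Parisi picture. See \cite{ns22} for an account of these pictures.

Write $\rho(f;h)$ for the covariance of $f$ and $h$ under $\rho$. Let $\mf(x,r)$ be the $\sigma$-field generated by the spins at distance at least $r$ from $x$. For an edge $e$ at the origin, define
\begin{gather*}
\pi_1(r):=\E\,\var_\rho\bigl(\rho(\sigma_0\mid\mf(0,r))\bigr),\qquad
\pi_2(r):=\E\,\var_\rho\bigl(\rho(\sigma_e\mid\mf(0,r))\bigr),\\
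\chi(r):=\sum_{|x|\le r}\E|\rho(\sigma_0;\sigma_x)|.
\end{gather*}
The first two are the point-to-set correlations of a spin and of a bond inside a pure state. Both tend to zero, since $\rho$ has a trivial tail. The following theorem is proved in Section \ref{fhsec}.

\begin{thm}\label{fhthm}
Suppose that replica symmetry holds. Then for all $r\ge 2$,
\[
\pi_1(r)\,\pi_2(r)\ge \frac{c\,q^2}{\beta^2\, r^{d-1}}\qquad\text{and}\qquad \chi(2r)\,\pi_2(r)\ge\frac{c\,q^2\,r}{\beta^2},
\]
where $c>0$ depends only on $d$. In particular, if $q>0$, then $\chi(r)/r\to\infty$ and
\[
\max\{\pi_1(r),\pi_2(r)\}\ge \sqrt{c}\,q\,\beta^{-1}r^{-(d-1)/2}.
\]
\end{thm}

So an ordered phase either breaks replica symmetry or has non-summable truncated correlations in its pure states. In neither case does it resemble a ferromagnet at low temperature.

In the droplet theory of Fisher and Huse \cite{fh86, fh88}, a droplet of diameter $r$ costs free energy $r^\theta$ and has a boundary of size $r^{d_s}$. That theory predicts $\pi_1(r)\asymp r^{-\theta}$, $\pi_2(r)\asymp r^{d_s-d-\theta}$ and $\chi(r)\asymp r^{d-\theta}$. With these values, each of the two product bounds in Theorem \ref{fhthm} reads $2\theta\le d_s-1$. Since $d_s\le d$, this contains the Fisher--Huse inequality $\theta\le(d-1)/2$.

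\subsection{Tail of the critical droplet}
Our last result is about the ground state on $\T_L$, which is almost surely unique up to a global flip. Fix an edge $e$ and all couplings other than $J_e$. As $J_e$ runs through $\R$, the ground state changes exactly once, at a value $c_e$. The set of spins that flip is the critical droplet of $e$. Let $\Sigma_e$ be its edge boundary. By the diameter of a set of edges we mean the diameter of the set of their endpoints.

Chatterjee \cite{chatterjee} showed that the expected volume of the critical droplet is at least of order $L$. The next theorem, proved in Section \ref{dropsec}, gives a bound at every scale, uniformly in the size of the system.

\begin{thm}\label{dropthm}
There is a constant $c>0$, depending only on $d$, such that for all integers $r\ge 1$ and $L\ge 40r$, and every edge $e$ of $\T_L$,
\[
\P(\operatorname{diam}\Sigma_e\ge r)\ge c\,r^{-d/2}.
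\]
\end{thm}

\subsection{Proof idea}
Suppose that $g$ decays like a large power. Then the conditional law of a spin, given all spins outside a box around it, is usually almost independent of those spins. Call a site defective if this fails. Whether a site is defective depends on the Gibbs sample, so different defects are not independent. A priori, a rare event could produce many of them at once.

To rule this out, we pass to the variables $\tJ_e=J_e\sigma_e$. Being defective is a local property of $\tJ$, and the law of $\tJ$ is uniformly log-concave at every temperature. Gaussian concentration then gives an exponential tail for the number of defects. Most of the spheres between two distant points therefore have no defects, and each such sphere erases a fixed fraction of the information passing through it.

A worst boundary condition has relative entropy at most of surface order. The exponential tail bounds the number of defects that it can create in terms of this entropy. On a well-chosen sphere, the entropy is in turn bounded by a small fraction of the number of defects. Iterating the two bounds makes the entropy small.

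Theorems \ref{fhthm} and \ref{dropthm} use a different argument. Reversing the couplings on a closed surface reverses the spins inside. Performing this reversal along a stationary Gaussian path shows that the spins inside must respond to the couplings on the surface.

\subsection{Related literature and open problems}
Criteria that upgrade polynomial mixing to exponential mixing without monotonicity go back to Dobrushin and Shlosman \cite{ds}; see \cite{dkp} for a treatment of disordered systems. These criteria assume control of all boundary conditions, which in Theorem \ref{sharpthm} is a conclusion. For the two-dimensional random field Ising model, Ding and Xia \cite{dx} proved exponential decay of the boundary influence, with the help of the FKG inequality. Freezing spins at equilibrium values is a familiar device in inference \cite{montanari} and in the theory of structural glasses \cite{cb}.

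The change of variables $J\mapsto\tJ$ is a gauge transformation of the kind exploited by Nishimori \cite{nishimori}. The concentration inequality that we apply to it comes from the Bakry--\'Emery criterion \cite{ledoux}. The bound on relative entropy by a transportation distance, in Lemma \ref{entlmm}, is of the type studied by Polyanskiy and Wu \cite{pw}.

The reversal of couplings on a closed surface is the main step in Chatterjee's proof of disorder chaos \cite{chatterjee}, which Chen, Kim and Sen \cite{cks} extended to positive temperature and to other models. The Gaussian path that we combine with it is due to Maurey and Pisier \cite{pisier}. The variance of the free energy difference between gauge-related boundary conditions has long been known to be at most of surface order (see \cite{ns92}; the bound is also attributed to unpublished work of Aizenman and Fisher). That is a form of $\theta\le(d-1)/2$ for domain walls, whereas Theorem \ref{fhthm} concerns correlations in pure states. Critical droplets have been studied extensively by Newman and Stein \cite{ns22, ns26}. For a recent proof of spin glass order on a hierarchical lattice, see Pei \cite{pei}.

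The main open question is whether $\beta_*$ is finite. Two others are suggested by Theorem \ref{sharpthm}. The first is whether the logarithm in (a) can be removed. The second is whether the theorem remains true when $g$ is defined using $Z=\emptyset$ alone. We cannot exclude that (b) is first triggered by a special frozen set, such as a hyperplane, at a temperature above the ordering temperature of the bulk.

\section{Proofs}\label{proofsec}

\subsection{Proof of Theorem \ref{sharpthm}}\label{sharpsec}
Fix $\bar\beta\ge\max\{\beta,1\}$. In this subsection and the next, $C$ and $c$ are positive constants that depend only on $d$ and $\bar\beta$, and may change from line to line. Conditional laws are denoted by $\law(\cdot\mid\cdot)$. The norm $\|\cdot\|$ is the $\ell^1$ norm, so that $\frac12\|p-p'\|$ is the total variation distance.

We will use two elementary facts. Let $p$ and $p'$ be laws of a finite sequence of signs, and let $m_i$ and $m_i'$ be the conditional means of the $i$th sign given the earlier ones. Coupling the signs one at a time gives
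\begin{equation}\label{chain}
\|p-p'\|\le\sum_i \E_p|m_i-m_i'|.
\end{equation}
Next, since $\sigma_y$ takes only the values $\pm1$, a direct computation gives
\begin{equation}\label{onestep}
\E\bigl|\E(\sigma_x\mid J,\sigma_Z,\sigma_y)-\E(\sigma_x\mid J,\sigma_Z)\bigr|=\E\bigl|\cov(\sigma_x,\sigma_y\mid J,\sigma_Z)\bigr|.
\end{equation}

\begin{lmm}\label{setlmm}
Let $X,Y,Z\subseteq\T_L$, with $Y$ at distance at least $r\ge1$ from $X$. Then
\[
\E\bigl\|\law(\sigma_X\mid J,\sigma_{Z\cup Y})-\law(\sigma_X\mid J,\sigma_Z)\bigr\|\le C|X|^2r^{d-1}g_L(r).
\]
\end{lmm}
\begin{proof}
Let $S$ be the set of sites at distance exactly $r$ from $X$, so that $|S|\le C|X|r^{d-1}$. By the Markov property, $\sigma_X$ is independent of $\sigma_Y$ given $J$ and $\sigma_{Z\cup S}$. By Jensen's inequality it therefore suffices to treat $Y=S$. Apply \eqref{chain} to the spins in $X$. In each term, add the sites of $S$ to the conditioning one at a time and use \eqref{onestep}. This gives $|X||S|$ terms, each at most $g_L(r)$.
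\end{proof}

The next lemma is our substitute for independence. Recall that $\tJ_e:=J_e\sigma_e$.

\begin{lmm}\label{conclmm}
Under $\P$, the vector $\tJ$ has a density $f$ proportional to
\[
\exp\Bigl(-\frac12\sum_e x_e^2+\beta\sum_e x_e-\log\mathcal{Z}(x)\Bigr).
\]
If $\Phi$ is $\Lambda$-Lipschitz in the Euclidean norm, then for all $t\ge0$,
\[
\P\bigl(\Phi(\tJ)\ge\E\Phi(\tJ)+t\bigr)\le e^{-t^2/(2\Lambda^2)}.
\]
\end{lmm}
\begin{proof}
For each fixed $\sigma$, the map $J\mapsto(J_e\sigma_e)_e$ preserves the Gaussian measure and the partition function. Summing the joint density of $(J,\sigma)$ over $\sigma$ gives the formula. The function $\log\mathcal{Z}$ is smooth and convex. The stated concentration inequality holds for every density that is proportional to the standard Gaussian density times $e^{-U}$ with $U$ smooth and convex \cite[Chapters 2 and 5]{ledoux}.
\end{proof}

We now define defects. Fix integers $r\ge1$, $R\ge6r$ and $L\ge2R$, and assume that
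\begin{equation}\label{hyp}
\sum_{s\ge r}s^{2d}g_L(s)\le R^{-24d}.
\end{equation}
Put $\delta:=R^{-3d}$. Let $z$ be a site and let $Y_z$ be a set of sites not containing $z$. Define
\[
I_z:=\{w:|w-z|<2r\}\setminus Y_z,\qquad Y_z':=\{w\in Y_z:|w-z|<r\}.
\]
Let $\mh_z$ be the $\sigma$-field generated by $J$ and the spins outside $I_z$. Let $J^z$ be the vector of couplings of the edges with both endpoints in $B(z,2r)$. Set
\[
m_z:=\E(\sigma_z\mid\mh_z),\qquad \bar m_z:=\E(\sigma_z\mid J^z,\sigma_{Y_z'}).
\]
Both are functions of $J^z$ and the spins in $B(z,2r)$. We call $z$ \emph{defective} if $|m_z-\bar m_z|>\delta$.

\begin{lmm}\label{loclmm}
Under \eqref{hyp}, $\E|m_z-\bar m_z|\le CR^{-24d}$.
\end{lmm}
\begin{proof}
Let $m^0:=\E(\sigma_z\mid J,\sigma_{Y_z'})$. By Lemma \ref{setlmm}, $\E|m_z-m^0|\le Cr^{d-1}g_L(r)$.

Let $V:=B(z,r-1)$, $p:=\law(\sigma_V\mid J)$ and $\bar p:=\E(p\mid J^z)$. Then $m^0$ and $\bar m_z$ are the conditional means of $\sigma_z$ given $\sigma_{Y_z'}$ under $p$ and $\bar p$ respectively. Hence $\E|m^0-\bar m_z|\le2\E\|p-\bar p\|$. We apply the $L^1$ Gaussian Poincar\'e inequality $\E|F-\E F|\le\sqrt{\pi/2}\,\E|\nabla F|$ \cite{pisier} to each coordinate of $p$, with $J^z$ held fixed. This gives
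\[
\E\|p-\bar p\|\le C\sum_{e\not\subseteq B(z,2r)}\E\biggl\|\frac{\partial p}{\partial J_e}\biggr\|=C\beta\sum_{e\not\subseteq B(z,2r)}\E\bigl|\E(\sigma_e\mid J,\sigma_V)-\avg{\sigma_e}\bigr|.
\]
Each edge in the sum is at some distance $s\ge r$ from $V$, and there are at most $Cs^{d-1}$ edges for each $s$. By Lemma \ref{setlmm}, each of them contributes at most $Cs^{d-1}g_L(s)$. Now use \eqref{hyp}.
\end{proof}

The following lemma is the main ingredient.

\begin{lmm}\label{deflmm}
Assume \eqref{hyp}. Take at most $(2R+1)^d$ distinct sites $z$, each with its own set $Y_z$, and let $N$ be the number of them that are defective. Then
\[
\E N\le CR^{-d}\qquad\text{and}\qquad\E\exp(cN/r^{7d})\le C.
\]
\end{lmm}
\begin{proof}
Fix one of the sites $z$, and let $n\le Cr^d$ be the number of edges in $B(z,2r)$. For any signs $(\varepsilon_w)$, the map $(J_e,\sigma_w)\mapsto(\varepsilon_eJ_e,\varepsilon_w\sigma_w)$ multiplies both $m_z$ and $\bar m_z$ by $\varepsilon_z$. Taking $\varepsilon=\sigma$ gives
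\[
|m_z-\bar m_z|=|h(\tJ^z)|,
\]
where $h(x)$, for $x\in\R^n$, is the value of $m_z-\bar m_z$ when $J^z=x$ and all spins equal $1$. We first show that $h$ is small on a whole neighborhood of $\tJ^z$, whose size does not depend on $R$.

Let $\alpha_0:=1/(100n\bar\beta)$. Adding to $x$ a complex vector with entries of modulus at most $\alpha_0$ multiplies each Boltzmann weight by a number within $0.011$ of $1$. It therefore multiplies each Gibbs probability by a number within $0.03$ of $1$. The same is true after averaging over the remaining couplings. Thus $h$ extends analytically to this polydisc around $x$, and $|h|\le4$ there.

Let $\alpha:=\alpha_0(4n)^{-2}$ and $Q:=[-\alpha,\alpha]^n$. By Cauchy's estimates along complex lines, $h(x+\cdot)$ is within $8(4n)^{-2\ell}$ of a polynomial of degree at most $\ell$ on $Q$, for every $\ell\ge0$. The supremum on $Q$ of the modulus of such a polynomial is at most $(4n)^\ell$ times the average of its modulus. To see this, expand it in products of Legendre polynomials, orthonormal for the uniform law on $Q$. A product of total degree $j$ has square at most $3^j$, and there are at most $n^j$ such products. So the reproducing kernel is bounded by $\sum_{j\le\ell}(3n)^j\le(4n)^\ell$. We conclude that
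\begin{equation}\label{supbd}
\sup_{\zeta\in Q}|h(x+\zeta)|\le\frac{(4n)^\ell}{|Q|}\int_Q|h(x+\zeta)|\,d\zeta+16(4n)^{-\ell}.
\end{equation}

Take $\zeta\in Q$, extended by zero to the other edges. The density in Lemma \ref{conclmm} satisfies
\[
\frac{f(x-\zeta)}{f(x)}\le\exp\Bigl(\sum_e|\zeta_e|(|x_e|+2\beta)\Bigr)\le C\exp\Bigl(\frac1n\sum_{e\subseteq B(z,2r)}|x_e|\Bigr).
\]
Since $|\tJ_e|=|J_e|$, the right side has a bounded second moment at $x=\tJ$. Also $|h|\le 2$ on $\R^n$. The Cauchy--Schwarz inequality and Lemma \ref{loclmm} now give $\E|h(\tJ^z+\zeta)|\le CR^{-12d}$. Choose $\ell$ with $(4n)^\ell\le R^{6d}<(4n)^{\ell+1}$. Then \eqref{supbd} gives
\[
\E\sup_{\zeta\in Q}|h(\tJ^z+\zeta)|\le CnR^{-6d}\le CR^{-5d}.
\]

Let $\psi_z(x):=(1-\alpha^{-1}\operatorname{dist}(x,\{|h|>\delta\}))_+$, with Euclidean distance. This function is $\alpha^{-1}$-Lipschitz, and $\psi_z(\tJ^z)=1$ if $z$ is defective. By the last display and Markov's inequality, $\P(\psi_z(\tJ^z)>0)\le CR^{-2d}$. Define
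\[
\Phi(\tJ):=\Bigl(\sum_z\psi_z(\tJ^z)^2\Bigr)^{1/2}.
\]
Then $N\le\Phi^2$ and $\E\Phi^2\le CR^{-d}$. Each edge lies in at most $Cr^d$ of the boxes $B(z,2r)$. So $\Phi$ is $\Lambda$-Lipschitz with $\Lambda^2=Cr^d\alpha^{-2}\le Cr^{7d}$. Lemma \ref{conclmm} gives $\E\exp(\Phi^2/(8\Lambda^2))\le C$, which completes the proof.
\end{proof}

Our first application improves the decay of $g_L$.

\begin{lmm}\label{decaylmm}
If $R\ge6r$ and \eqref{hyp} holds, then $g_L(R)\le C\exp(-cR/r^{8d+1})$.
\end{lmm}
\begin{proof}
We may assume that $L\ge2R$, since otherwise $g_L(R)=0$. Fix $Z$ and $x,y$ with $|x-y|\ge R$. Let $k:=\lfloor R/(6r)\rfloor$ and $D:=(8r+1)^d$. For $0\le i\le2k$, let $S_i:=\{z:|z-y|=3ri\}$.

For each $0\le j<k$, order the sites of $S_{2j+1}\setminus Z$. For each such site $z$, let $Y_z$ consist of $Z$ and the sites preceding $z$ in that sphere. Let $\mg_j$ be the event that no site of $S_{2j+1}\setminus Z$ is defective. Let $\mf_j$ be generated by $J$, $\sigma_Z$ and the spins in $B(y,6rj)$, and put
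\[
u_j:=\P(\mg_j^c\mid\mf_j).
\]
Then $\mg_j\in\mf_{j+1}$. By the Markov property, $u_j$ is a function of $J$, $\sigma_Z$ and $\sigma_{S_{2j}}$. Let $\nu_j$ be the law on the spins in $S_{2j+1}\setminus Z$ under which $\sigma_z$ has conditional mean $\bar m_z$ given its predecessors. This law depends only on $J$ and $\sigma_Z$. We claim that
\begin{equation}\label{erase}
u_j\le\frac1{24D}\quad\Longrightarrow\quad\frac12\bigl\|\law(\sigma_{S_{2j+1}\setminus Z}\mid\mf_j)-\nu_j\bigr\|\le\frac14.
\end{equation}

To prove this, let $\P_j:=\P(\cdot\mid\mf_j)$ and $\P^*:=\P_j(\cdot\mid\mg_j)$. These measures are at total variation distance $u_j$. For $z\in S_{2j+1}\setminus Z$, the $\sigma$-field $\mh_z$ contains $\mf_j$ and the spins preceding $z$. On $\mg_j$,
\[
|\E^*(\sigma_z\mid\mh_z)-\bar m_z|\le\delta+2\,\P(\mg_j^c\mid\mh_z).
\]
By \eqref{chain} and Jensen's inequality, the distance in \eqref{erase} is therefore at most
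\[
u_j+(2R+1)^d\delta+2\sum_z\E_j\bigl[1_{\mg_j}\P(\mg_j^c\mid\mh_z)\bigr].
\]
The expectation in the sum equals $\E_j[1_{\mg_j^c}\P(\mg_j\mid\mh_z)]$. A defect at distance more than $4r$ from $z$ is $\mh_z$-measurable, and it forces $\P(\mg_j\mid\mh_z)=0$. Thus $\sum_z\P(\mg_j\mid\mh_z)\le D$ on $\mg_j^c$. Since $(2R+1)^d\delta\le1/8$, the distance is at most $1/8+3Du_j$. This proves \eqref{erase}.

The variables $u_j-1_{\mg_j^c}$ are bounded martingale differences, and $\sum_j1_{\mg_j^c}$ is at most the total number $N$ of defects. By the Azuma--Hoeffding inequality and Lemma \ref{deflmm},
\begin{equation}\label{fewbad}
\P\Bigl(\sum_ju_j\ge\frac k{72D}\Bigr)\le e^{-ck/D^2}+\P\Bigl(N\ge\frac k{144D}\Bigr)\le Ce^{-ck/r^{8d}}.
\end{equation}
Outside this event, fewer than $k/3$ indices have $u_j>1/(24D)$.

Given $J$ and $\sigma_Z$, the sequence $\sigma_{S_0},\ldots,\sigma_{S_{2k}}$ is a Markov chain. Start two copies independently, and couple each transition maximally, so that the copies stay together once they meet. The second copy is then independent of the starting value of the first. Since $|x-y|\ge6rk$, the Markov property and \eqref{onestep} show that $\E|\cov(\sigma_x,\sigma_y\mid J,\sigma_Z)|$ is at most twice the probability that the copies never meet.

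If both copies have $u_j\le1/(24D)$, then by \eqref{erase} they agree at step $2j+1$ with conditional probability at least $1/2$. There are at least $k/3$ such indices, unless the event in \eqref{fewbad} occurs for one of the copies. So the probability that they never meet is at most $2^{-k/3}+Ce^{-ck/r^{8d}}$.
\end{proof}

\begin{lmm}\label{bootlmm}
Suppose that $r^\kappa g_L(r)\le K$ for all $r$. Then there is $R_0$, depending only on $K$, $d$ and $\bar\beta$, such that for all $R\ge R_0$, condition \eqref{hyp} holds with $r=\lceil(\log R)^{8d+3}\rceil$, and
\[
g_L(R)\le\exp\bigl(-R/(\log R)^{(8d+3)^2}\bigr).
\]
\end{lmm}
\begin{proof}
The sum in \eqref{hyp} is at most $CKr^{2d+1-\kappa}$, and $\kappa-2d-1>24d(8d+2)$. So \eqref{hyp} holds for large $R$ with $r=\lceil R^{1/(8d+2)}\rceil$. Lemma \ref{decaylmm} then gives $g_L(R)\le C\exp(-cR^{1/(8d+2)})$ for all large $R$. With this bound, \eqref{hyp} holds for large $R$ with $r=\lceil(\log R)^{8d+3}\rceil$. Apply Lemma \ref{decaylmm} once more.
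\end{proof}

We turn to the worst boundary condition. Suppose that $\sup_r r^\kappa g(r)<\infty$. Let $R$ be large, $L:=10R$ and $r:=\lceil(\log R)^{8d+3}\rceil$, so that \eqref{hyp} holds. We identify $B_R\subseteq\T_L$ with the same box in $\Z^d$. Below, $M$ denotes a power of $\log R$ whose exponent depends only on $d$ and may change from line to line.

Fix integers $s$ and $T$ with $R/2<s-3rT$ and $s+3rT<R$. For $0\le t\le T$, define
\[
A_t:=\bigl\{z:\bigl||z|-s\bigr|\le3rt\bigr\},\qquad S_t:=\bigl\{z:\bigl||z|-s\bigr|=3rt\bigr\}.
\]
So the $A_t$ are nested annuli, and $S_t$ now denotes the boundary of $A_t$. Let $\tau=\tau(J)$ be a configuration on $S_T$ that depends measurably on $J$. Let $\P'$ be the law of $(J,\sigma)$ when $J$ is Gaussian and $\sigma$ is drawn from the Gibbs measure conditioned on $\sigma_{S_T}=\tau$.

Let $H_t$ be the relative entropy of the law of $(J,\sigma_{S_t})$ under $\P'$ with respect to its law under $\P$. By the Markov property, $H_t$ is also the relative entropy for $(J,\sigma_{A_t})$. In particular, it is nondecreasing in $t$. Given the other spins, each value of $\sigma_z$ has probability at least $\frac12\exp(-2\beta\sum_{e\ni z}|J_e|)$. Hence
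\begin{equation}\label{start}
H_T\le CR^d.
\end{equation}

For $t<T$, split $S_t$ into the $r^d$ residue classes modulo $r\Z^d$, and order its sites class by class. For $z\in S_t$, let $Y_z$ be the set of its predecessors. Let $N_t$ be the number of defective sites in $S_t$.

\begin{lmm}\label{entlmm}
For $t<T$, $H_t\le M(\E'N_t+R^{-1})$.
\end{lmm}
\begin{proof}
Let $p$ and $p'$ be the laws of $\sigma_{S_t}$ given $J$ under $\P$ and $\P'$. Let $\nu$ be the law under which $\sigma_z$ has conditional mean $\bar m_z$ given its predecessors.

Generate samples from $p'$ and $\nu$ site by site, using the same uniform random variable at each site. Say that an error occurs at $z$ if this variable would produce different signs under the two rules, when both are applied to the earlier spins of the $p'$ sample. Since $I_z$ is disjoint from $S_T$, we have $\E'(\sigma_z\mid\mh_z)=m_z$. So an error occurs at $z$ with probability at most $\E'|m_z-\bar m_z|$.

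If the samples disagree at $z$, then either an error occurs at $z$, or they disagree somewhere in $Y_z'$. The sites of $Y_z'$ are within distance $r$ of $z$ and belong to earlier classes. Therefore every disagreement is within distance $r^{d+1}$ of an error. The expected number of disagreements is thus at most $M(\E'N_t+R^d\delta)$. The same argument applies to $p$ and $\nu$, and $\E N_t\le CR^{-d}$. Combining the two couplings, we get for each $J$ a coupling $(\eta,\eta')$ of $p$ and $p'$ whose expected number of disagreements $v(J)$ satisfies
\[
\E v\le M(\E'N_t+R^{-1}).
\]

Changing one spin changes $\log p$ by at most $\lambda:=4d\beta\max_{e\subseteq B_R}|J_e|$. Write $\operatorname{Ent}$ for Shannon entropy, with $J$ fixed. The relative entropy of $p'$ with respect to $p$ equals
\[
\E\bigl(\log p(\eta)-\log p(\eta')\mid J\bigr)+\operatorname{Ent}(\eta)-\operatorname{Ent}(\eta')\le\lambda v+\sum_{z\in S_t}\operatorname{Ent}(\eta_z\eta_z').
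\]
A sign that is $-1$ with probability $a$ has entropy at most $2da\log R+2R^{-2d}$, by comparison with a sign that is $-1$ with probability $R^{-2d}$. So the sum is at most $2dv\log R+CR^{-d}$. Finally, $v\le CR^d$ and Gaussian tail bounds give $\E(\lambda v)\le C(\log R)\E v+R^{-1}$. Averaging over $J$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharpthm}]
The two alternatives exclude each other. Suppose that (b) fails, so that $\sup_r r^\kappa g(r)<\infty$. Lemma \ref{bootlmm} gives the bound on $g$, and it remains to bound $W$.

Take integers $1\le k\le u\le T$. The sum $N_{u-k}+\cdots+N_{u-1}$ is a function of $(J,\sigma_{A_u})$. For any bounded function $F$ of these variables, $\E'F\le H_u+\log\E e^F$. So Lemma \ref{deflmm} gives
\[
\sum_{t=u-k}^{u-1}\E'N_t\le Cr^{7d}(H_u+1).
\]
Apply Lemma \ref{entlmm} to the index of the smallest term, and use the monotonicity of $H_t$. This gives
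\[
H_{u-k}\le M\Bigl(\frac{H_u+1}{k}+\frac1R\Bigr),
\]
where $M$ does not depend on $k$, $s$, $T$ or $\tau$. With this $M$, choose $k:=\lceil1000M\rceil$ and $T:=k\lceil d\log R\rceil$. For large $R$ we have $H_{u-k}\le(H_u+2)/1000$. Iterating from \eqref{start} gives $H_0\le1/200$.

Now let $\tau(J)$ maximize the total variation distance between $\law(\sigma_{S_0}\mid J,\sigma_{S_T}=\tau)$ and $\law(\sigma_{S_0}\mid J)$. By Pinsker's inequality, the expected value of this maximum is at most $\sqrt{H_0/2}\le1/20$. So with probability at least $4/5$ the maximum is at most $1/4$. In that case, any two boundary conditions on $S_T$ give laws on $S_0$ that are within total variation distance $1/2$. Call the annulus $A_T$ good if it has this last property, which depends only on the couplings in $A_T$.

The annulus has thickness $6rT\le M$. By varying $s$, we can therefore find at least $R/M$ disjoint annuli of this kind in $\{R/2<|z|<R\}$. They are good independently of each other. Under a boundary condition on $\{|z|=R\}$, the spins on concentric spheres, read inward, form a Markov chain whose transition kernels do not depend on the boundary condition. The kernel from the outer sphere of an annulus to its middle sphere is a mixture of the laws on $S_0$ considered above. So for a good annulus, this kernel contracts total variation distance by a factor of $1/2$. It follows that
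\[
W(R)\le\E\bigl(2^{-\#\{\text{good annuli}\}}\bigr)\le(3/5)^{R/M}.
\]
Finally, the restriction of any Gibbs state to $B_{R/2}$ is a mixture of the laws appearing in the definition of $W(R)$. Since $W(R)\to0$, the Gibbs state is almost surely unique.
\end{proof}

\subsection{Proof of Theorem \ref{openthm}}\label{opensec}
Let $\beta_0$ be massive. We consider $\beta\in[\beta_0/2,2\beta_0]$ and take $\bar\beta:=\max\{2\beta_0,1\}$. Define
\[
K_L(\beta):=\max_r r^\kappa g_L(r),
\]
which is a continuous function of $\beta$.

\begin{lmm}\label{liplmm}
If $K_L(\beta)\le K$, then for all $x$, $y$ and $Z$,
\[
\biggl|\frac{d}{d\beta}\E\bigl|\cov(\sigma_x,\sigma_y\mid J,\sigma_Z)\bigr|\biggr|\le C_1,
\]
where $C_1$ depends only on $K$, $d$ and $\beta_0$.
\end{lmm}
\begin{proof}
Let $X:=\{x,y\}$. For a law $\nu$ of $\sigma_X$, let $\psi(\nu):=|\cov_\nu(\sigma_x,\sigma_y)|$. Then $\psi\le1$ and $|\psi(\nu)-\psi(\nu')|\le3\|\nu-\nu'\|$. Write $\nu_Y:=\law(\sigma_X\mid J,\sigma_Y)$ and $G:=\avg{\psi(\nu_Z)}$. Since $G$ is a bounded function of $\beta J$, differentiating the density of $\beta J$ gives
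\[
\frac{d}{d\beta}\E G=\frac1\beta\sum_e\E\bigl[(J_e^2-1)G\bigr]=\frac1\beta\sum_e\E\bigl[(J_e^2-1)(G-G^e)\bigr],
\]
where $G^e$ is the value of $G$ when $J_e$ is replaced by $0$.

Let $e=\{u,v\}$ be at distance at least $2s$ from $X$, where $s\ge1$. Let $Z'$ be the set of sites of $Z$ at distance less than $s$ from $X$, and put
\[
\Delta:=\bigl\langle\|\nu_{Z\cup\{u,v\}}-\nu_{Z'}\|\bigr\rangle+\bigl\langle\|\law(\sigma_u,\sigma_v\mid J,\sigma_{Z'})-\law(\sigma_u,\sigma_v\mid J)\|\bigr\rangle.
\]
Then $\Delta\le4$, and $\E\Delta\le Cs^{d-1}g_L(s)$ by Lemma \ref{setlmm}.

Let $\avg{\cdot}^e$ be the Gibbs average with $J_e$ replaced by $0$. Its density with respect to $\avg{\cdot}$ is a function of $\sigma_e$, bounded by $e^{2\beta|J_e|}$. So the conditional law of $\sigma_X$ given $\sigma_{Z\cup\{u,v\}}$ is the same under both measures. Under either measure, the conditional law given $\sigma_Z$ is an average of this one. By Jensen's inequality,
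\[
|G-\avg{\psi(\nu_{Z'})}|\le3\Delta,\qquad|G^e-\avg{\psi(\nu_{Z'})}^e|\le3e^{2\beta|J_e|}\Delta.
\]
The second term in $\Delta$ gives $|\avg{\psi(\nu_{Z'})}^e-\avg{\psi(\nu_{Z'})}|\le e^{2\beta|J_e|}\Delta$. By the Cauchy--Schwarz inequality,
\[
\bigl|\E\bigl[(J_e^2-1)(G-G^e)\bigr]\bigr|\le C\bigl(Ks^{d-1-\kappa}\bigr)^{1/2}.
\]
There are at most $Cs^{d-1}$ edges at distance $2s$ or $2s+1$ from $X$, so these bounds are summable. The boundedly many remaining edges contribute at most $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{openthm}]
Let $K_0:=\sup_LK_L(\beta_0)<\infty$. By Lemma \ref{bootlmm}, there is $r_1$, not depending on $L$, such that $K_L(\beta)\le K_0+2$ implies $r^\kappa g_L(r)\le1$ for all $r\ge r_1$. Let $C_1$ be the constant in Lemma \ref{liplmm} for $K=K_0+2$, and let $\varepsilon:=\min\{\beta_0/2,\ r_1^{-\kappa}/C_1\}$.

Consider a subinterval of $[\beta_0-\varepsilon,\beta_0+\varepsilon]$ that contains $\beta_0$ and on which $K_L\le K_0+2$. On this subinterval, Lemma \ref{liplmm} gives $r^\kappa g_L(r)\le K_0+1$ for $r<r_1$. Hence $K_L\le K_0+1$ there. By continuity, $K_L\le K_0+1$ on the whole interval. As $\varepsilon$ does not depend on $L$, Theorem \ref{sharpthm} shows that every $\beta$ in the interval is massive.
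\end{proof}

\subsection{Proof of Theorem \ref{fhthm}}\label{fhsec}
In this subsection and the next, constants depend only on $d$.

\begin{lmm}\label{cutlmm}
Suppose that replica symmetry holds. For every finite $A\subseteq\Z^d$ and $x\in A$,
\[
q\le\sqrt{\frac\pi2}\,\beta\,\E\Bigl(\sum_{e\in\partial A}\rho(\sigma_x;\sigma_e)^2\Bigr)^{1/2}.
\]
\end{lmm}
\begin{proof}
Let $\gamma$ and $\gamma'$ be independent standard Gaussian vectors, and put $\gamma_t:=\gamma\cos t+\gamma'\sin t$. For each $t$, the vector $\gamma_t$ and its derivative in $t$ are independent and standard Gaussian. So for a smooth odd function $F$ with bounded gradient,
\begin{equation}\label{odd}
\E|F(\gamma)|=\frac12\E|F(\gamma_\pi)-F(\gamma_0)|\le\sqrt{\frac\pi2}\,\E|\nabla F(\gamma)|.
\end{equation}

Take $R$ so large that $A\subseteq B_{R-2}$, and let $S:=\{z:|z|=R\}$. On a large torus, for a configuration $\tau$ on $S$, let $F_\tau:=\avg{\sigma_x1_{\{\sigma_S=\tau\}}}$. Reversing the couplings in $\partial A$ has the same effect on the Gibbs measure as reversing the spins in $A$. So $F_\tau$ is an odd function of $(J_e)_{e\in\partial A}$. Also,
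\[
\frac{\partial F_\tau}{\partial J_e}=\beta\bigl\langle\sigma_x(\sigma_e-\avg{\sigma_e})1_{\{\sigma_S=\tau\}}\bigr\rangle.
\]
Apply \eqref{odd} with the other couplings fixed, average over them, and sum over $\tau$. Both sides of the resulting inequality are expectations of bounded continuous functions of the Gibbs measure. Passing to the limit, we get
\[
\E|\Gamma(\sigma_x\mid\sigma_S)|\le\sqrt{\frac\pi2}\,\beta\,\E\Bigl(\sum_{e\in\partial A}\Gamma\bigl(\sigma_x(\sigma_e-\Gamma(\sigma_e))\mid\sigma_S\bigr)^2\Bigr)^{1/2}.
\]
By the Markov property, we may condition on $\mf(0,R)$ instead of $\sigma_S$. As $R\to\infty$, backward martingale convergence turns these conditional expectations into expectations under $\rho$. The left side becomes $\E|\rho(\sigma_x)|\ge q$. On the right side, $\Gamma(\sigma_e)=\rho(\sigma_e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fhthm}]
Take $A:=B_{2r}$, so that $|\partial A|\le Cr^{d-1}$. For $e\in\partial A$, let $u$ be the endpoint of $e$ in $A$. Define
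\[
M_e:=\rho(\sigma_e\mid\mf(u,r)),\qquad M_0:=\rho(\sigma_0\mid\mf(0,r)).
\]
Let $v_e$ and $v_0$ be their variances under $\rho$. Then $\E v_e=\pi_2(r)$ and $\E v_0=\pi_1(r)$.

The spin $\sigma_0$ is $\mf(u,r)$-measurable. By the Markov property, $M_e$ depends only on the spins at distance exactly $r$ from $u$, so it is $\mf(0,r)$-measurable. Hence $\rho(\sigma_0;\sigma_e)=\rho(M_0;M_e)$, and so $\rho(\sigma_0;\sigma_e)^2\le v_0v_e$. By Lemma \ref{cutlmm} and the Cauchy--Schwarz inequality,
\[
q\le C\beta\,\E\Bigl(v_0\sum_{e\in\partial A}v_e\Bigr)^{1/2}\le C\beta\bigl(\pi_1(r)\,r^{d-1}\pi_2(r)\bigr)^{1/2}.
\]
This is the first inequality.

For $x\in B_r$, let $n_x:=\sum_{y\in B_r}|\rho(\sigma_x;\sigma_y)|$. Then $n_x>0$ and $\E n_x\le\chi(2r)$. For any real numbers $(t_x)_{x\in B_r}$, we have $\var_\rho(\sum t_x\sigma_x)\le\sum n_xt_x^2$. Fix $e\in\partial A$ and take $t_x:=\rho(\sigma_x;\sigma_e)/n_x$. Since the spins in $B_r$ are $\mf(u,r)$-measurable,
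\[
\sum_xn_xt_x^2=\rho\Bigl(\sum_xt_x\sigma_x;M_e\Bigr)\le\Bigl(v_e\sum_xn_xt_x^2\Bigr)^{1/2}.
\]
Thus $\sum_x\rho(\sigma_x;\sigma_e)^2/n_x\le v_e$. Sum Lemma \ref{cutlmm} over $x\in B_r$ and apply the Cauchy--Schwarz inequality with weights $n_x$. This gives
\begin{align*}
|B_r|\,q&\le C\beta\Bigl(\E\sum_xn_x\Bigr)^{1/2}\Bigl(\E\sum_{e\in\partial A}\sum_x\frac{\rho(\sigma_x;\sigma_e)^2}{n_x}\Bigr)^{1/2}\\
&\le C\beta\bigl(|B_r|\,\chi(2r)\,r^{d-1}\pi_2(r)\bigr)^{1/2},
\end{align*}
which is the second inequality. The remaining claims follow because $\pi_2(r)\to0$ and $\chi$ is nondecreasing.
\end{proof}

\subsection{Proof of Theorem \ref{dropthm}}\label{dropsec}
The space of couplings is divided into finitely many polyhedral cones, on each of which the ground state pair is constant. For a set of edges $\Sigma$, let $F_\Sigma$ be the union of the facets across which $\sigma_e$ changes exactly for $e\in\Sigma$. Each such facet has a normal vector with entries $\pm1$ on $\Sigma$ and $0$ elsewhere.

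Let $\varphi$ be the standard Gaussian density. Projecting along the coordinate axis of an edge $e\in\Sigma$ shows that the Gaussian surface measure of $F_\Sigma$ is $|\Sigma|^{1/2}\nu(\Sigma)$, where
\begin{equation}\label{nudef}
\nu(\Sigma):=\E\bigl[\varphi(c_e)1_{\{\Sigma_e=\Sigma\}}\bigr]\le\varphi(0)\,\P(\Sigma_e=\Sigma).
\end{equation}
In particular, $\nu(\Sigma)$ does not depend on the choice of $e\in\Sigma$. Now fix the couplings outside a set of edges $\Pi$. The same projection shows that the slice of $F_\Sigma$ in $\R^\Pi$ has expected Gaussian surface measure $|\Sigma\cap\Pi|^{1/2}\nu(\Sigma)$.

Say that $\Sigma$ separates $x$ and $y$ if it is the edge boundary of a set containing exactly one of them. For $w\in\{1,\ldots,r\}^{d-1}$, let $x_w:=(0,w)$ and $y_w:=(10r,w)$. For $3r\le k<4r$, let $\Pi_k:=\partial B_k$. Reversing the couplings in $\Pi_k$ reverses the ground state value of $\sigma_{x_w}\sigma_{y_w}$. So for almost every value of the other couplings, the set where this product is $1$ has Gaussian measure $1/2$ in $\R^{\Pi_k}$. By the Gaussian isoperimetric inequality \cite[Chapter 2]{ledoux}, its boundary has surface measure at least $\varphi(0)$. Hence
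\begin{equation}\label{iso}
\sum_{\Sigma\text{ separating }x_w,\,y_w}|\Sigma\cap\Pi_k|^{1/2}\,\nu(\Sigma)\ge\varphi(0).
\end{equation}

Every $\Sigma$ that contributes to \eqref{iso} has diameter at least $r$. Otherwise it would lie in a box of radius $r$ around an endpoint of an edge of $\Pi_k$. The complement of this box is connected and contains $x_w$ and $y_w$, so $\Sigma$ could not separate them.

Let $n(\Sigma)$ be the number of edges of $\Sigma$ in $B_{10r}$. The $r$ sets $\Pi_k$ are disjoint, so the average over $k$ of $|\Sigma\cap\Pi_k|^{1/2}$ is at most $(n(\Sigma)/r)^{1/2}$. The straight segments from $x_w$ to $y_w$ are also disjoint, and $\Sigma$ meets each segment whose endpoints it separates. So the fraction of $w$ for which $\Sigma$ separates $x_w$ and $y_w$ is at most
\[
\min\{1,\,n(\Sigma)/r^{d-1}\}\le(n(\Sigma)/r^{d-1})^{1/2}.
\]
Averaging \eqref{iso} over $k$ and $w$, and then using \eqref{nudef}, we obtain
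\[
\varphi(0)\le r^{-d/2}\sum_{\operatorname{diam}\Sigma\ge r}n(\Sigma)\,\nu(\Sigma)\le\varphi(0)\,r^{-d/2}\sum_{e\subseteq B_{10r}}\P(\operatorname{diam}\Sigma_e\ge r).
\]
The last sum has at most $Cr^d$ terms, and they are equal by the symmetry of the torus. This completes the proof.

\end{document}
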